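\documentclass[11pt]{article}
\usepackage{a4, amsfonts, amsmath, amssymb, amsthm, enumerate}

\newtheorem{satz}{Theorem}[section]
\newtheorem{defin}[satz]{Definition}
\newtheorem{hl}[satz]{Proposition}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{ko}[satz]{Corollary}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\eop}{{\hfill $\Box$ \vspace{2mm}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tor}{\operatorname{tor}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{If all geodesics are closed on a homogeneous lens space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_q$ be the quotient of $S^{2k+1}\subset\C^{k+1}$, $k\ge1$, by the $q$-th roots of unity. We prove that for $q\ge4$ every $C^\infty$ Riemannian metric on $L_q$ whose geodesics are all closed has constant curvature. Uniqueness of this kind was known for the real projective spaces and the manifolds which they cover. For odd $q$ it is new, and it holds although the round metric has an infinite dimensional space of infinitesimal deformations preserving the closedness of the geodesics. As a corollary we obtain the same uniqueness on all homogeneous spherical space forms except the spheres and their quotients by $\Z_3$.
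\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Which manifolds carry exactly one metric, up to isometry and scaling, whose geodesics are all closed? Spheres carry many. Pries proved in [P], building on Green [Gr] and on Gromoll and Grove [G], that $\R P^2$ carries only one. Lin and Schmidt [LS] extended this to $\R P^n$ for $n\ge4$, using the theorem of Radeschi and Wilking [RW]; the missing ingredient for $n=3$ has been supplied by Dittmer [D]. These results pass to all spherical space forms with fundamental group of even order. To our knowledge uniqueness has not been proved for any other manifold.

In all these cases the covering sphere has an antipodal map. It forces all geodesics from a point to refocus, and it rules out deformations already at first order. For a fundamental group of odd order there is no such map, and first order deformations exist in abundance (see section 3). We show that uniqueness holds nevertheless on the homogeneous lens spaces of odd order $q\ge5$, in every odd dimension (theorem 2.8). This gives:

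\medskip
\noindent{\it Let $M$ be homeomorphic to a homogeneous spherical space form whose fundamental group has order different from $1$ and $3$. If all geodesics of $(M,g)$ are closed, then $g$ has constant curvature.}
\medskip

No curvature bound, closeness to the round metric or absence of self-intersections is assumed. The proof has three steps. Reidemeister torsion determines how the deck group moves its invariant geodesics. An index count shows that these geodesics foliate the covering sphere. Finally a sharp inequality along the leaves bounds the volume from below; since the volume is known, equality holds, and the foliation is given by a Killing field. Its flow contains the missing antipodal map.

The method does not settle $L_3$, the general inhomogeneous lens space, or the projective spaces over $\C$, $\mathbb H$ and the octonions. In dimension three we rely on the preprint [D]. Throughout, metrics are $C^\infty$, geodesics have unit speed, and $\Phi$ is the geodesic flow on the unit tangent bundle. The standard reference is [Bs].

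\section{Preliminaries}

\begin{defin}
A P-manifold is a Riemannian manifold all of whose geodesics are closed. It is a $C_{2\pi}$-manifold if every orbit of $\Phi$ has least period $2\pi$. The homogeneous lens space $L_q$ of dimension $2k+1$ is the quotient of $S^{2k+1}\subset\C^{k+1}$ by multiplication with $e^{2\pi i/q}$.
\end{defin}

\begin{satz}[Radeschi--Wilking, Dittmer]
A P-manifold homeomorphic to $S^n$, $n\ge3$, becomes a $C_{2\pi}$-manifold after scaling.
\end{satz}
\pf See theorem A in [RW] for $n\ge4$ and theorem A in [D] for $n=3$. \eop

\begin{satz}[Berger--Kazdan]
If the injectivity radius and the diameter of a simply connected closed $n$-manifold are both $\pi$, and the cut locus of each point is a single point, then its volume is at least $\vol(S^n)$. Equality holds only for the unit sphere.
\end{satz}
\pf See appendices D and E of [Bs]. \eop

From now on $n=2k+1\ge3$, and $\Sigma$ is a $C_{2\pi}$-manifold homeomorphic to $S^n$. The flow $\Phi$ is a free action of $S^1=\R/2\pi\Z$ on $S\Sigma$. The quotient $N=S\Sigma/S^1$ is a closed symplectic manifold of dimension $4k$. Let $e\in H^2(N;\Z)$ be the Euler class of $S\Sigma\to N$.

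The next two lemmas are classical. The first belongs to the Bott--Samelson theorem (see chapter 7 of [Bs]), and the volume in the second is due to Weinstein [We] and Yang [Y]. We give proofs to make clear that the geodesics need not be simple.

\begin{lem}
Every geodesic of $\Sigma$ has $n-1$ conjugate points in $(0,2\pi)$, counted with multiplicity. Its index as a closed geodesic of length $2\pi$ is $n-1$.
\end{lem}
\pf All normal Jacobi fields are $2\pi$-periodic, so there is a conjugate point of multiplicity $n-1$ at $2\pi$. Hence the number $\iota$ of conjugate points in $(0,2\pi)$ is the same for all geodesics. A periodic normal field is the sum of a Jacobi field and a field vanishing at $0$. Therefore the $j$-th iterate has index $j\iota+(j-1)(n-1)$ as a closed geodesic.

The $j$-th iterates form a nondegenerate critical manifold of the energy on the free loop space $\mathcal L\Sigma$. For $j\ge2$ its index is at least $\iota+2$. By Morse--Bott theory the first nonzero group $H_d(\mathcal L\Sigma,\Sigma;\Z_2)$ has degree $d=\iota$. For a homotopy $n$-sphere this degree is $n-1$. \eop

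\begin{lem}
The cohomology of $N$ is free abelian and vanishes in odd degrees. It has rank two in degree $2k$ and rank one in the other even degrees from $0$ to $4k$. Moreover $|e^{2k}[N]|=2$ and $\vol(\Sigma)=\vol(S^n)$.
\end{lem}
\pf The manifold $S\Sigma$ has the cohomology of $S^{2k}\times S^{2k+1}$. The Gysin sequence shows that below degree $2k$ the cohomology of $N$ is freely generated by the powers of $e$, and it gives an exact sequence
$$0\to\Z e^k\to H^{2k}(N;\Z)\to\Z\to0 .$$
Poincar\'e duality gives the remaining groups. Note that $e^k$ is primitive.

Let $z\in H_{2k}(N;\Z)$ be the class of the sphere $S_x\Sigma\to N$. Then $e^k(z)=0$. The preimage of this cycle in $S\Sigma$ is parametrized by $S_x\Sigma\times S^1$. Intersecting with a fibre $S_y\Sigma$ we see that $z\cdot z$ is, up to sign, the degree of
$$S_x\Sigma\times S^1\to\Sigma,\qquad (v,t)\mapsto\exp_x(tv).$$
For a regular value $y\ne x$ this degree is $\pm\sum(-1)^{\operatorname{ind}c}$, where $c$ runs over the geodesics from $x$ to $y$ which are shorter than $2\pi$. By lemma 1.4 these have index at most $n-1$, and all other geodesics from $x$ to $y$ have index at least $2(n-1)\ge n+1$. So the short geodesics give the cells of a complex whose homology is that of $\Omega S^n$ in degrees $\le n-1$. The sum is therefore $1+(-1)^{n-1}=2$.

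Thus $|z\cdot z|=2$, and $z$ is primitive. Two orthogonal primitive vectors of nonzero square in a unimodular lattice of rank two have squares of the same absolute value. Hence $|e^{2k}[N]|=2$.

The contact volume of $S\Sigma$ equals $(2\pi)^n|e^{2k}[N]|$, and it is also $\vol(\Sigma)$ times a constant depending only on $n$. The same holds for the unit sphere, so the volumes agree. \eop

\begin{defin}
Let $h$ be an isometry of $\Sigma$ without fixed points. A geodesic $\gamma$ is an axis of $h$ with translation $\delta$ if $h\gamma(t)=\gamma(t+\delta)$ for all $t$.
\end{defin}

If $x$ minimizes $d(x,hx)$, the first variation formula shows that a shortest geodesic from $x$ to $hx$ is an axis with translation $d(x,hx)$.

Suppose that $h^q=Id$ and that $\gamma$ is an axis with translation $T=2\pi/q$. Let $V$ be the space of normal Jacobi fields along $\gamma$, with the symplectic form
$$\omega(Y,Z)=\langle Y,Z'\rangle-\langle Y',Z\rangle .$$
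The map $(\tau Y)(t)=dh^{-1}Y(t+T)$ is symplectic and satisfies $\tau^q=Id$. Hence $W=\ker(\tau-Id)$ is a symplectic subspace; let $2m$ be its dimension. For $\theta\in\R$ consider the Hermitian form
$$I_\theta(Z)=\int_0^T|Z'|^2-\langle R(Z,\dot\gamma)\dot\gamma,Z\rangle\,dt$$
on the complex normal $H^1$-fields with $Z(t+T)=e^{i\theta}dh\,Z(t)$. Its kernel is the $e^{i\theta}$-eigenspace of $\tau$, so it is trivial unless $\theta\in T\Z$. Let $\Lambda(\theta)$ be its index.

\begin{lem}[Bott]
\begin{enumerate}[i)]
\item $\Lambda$ is even, $2\pi$-periodic, lower semicontinuous, and constant on each interval $(jT,(j+1)T)$.
\item $\sum_{j=0}^{q-1}\Lambda(jT)=2k$.
\item If $l\ge1$ and $d(x,h^lx)\ge lT$ for all $x$, then $\Lambda(2\pi a/l)=0$ for all $a\in\Z$.
\item $\Lambda(\theta)=\Lambda(0)+m$ for $0<\theta<T$.
\end{enumerate}
\end{lem}
\pf This is the iteration theory of [Bo]. Write $Z=e^{i\theta t/T}U$ with $U(t+T)=dh\,U(t)$. Then
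$$I_\theta(Z)=I_0(U)+\frac{2\theta}{T}\int_0^T\operatorname{Im}\langle U',U\rangle\,dt+\frac{\theta^2}{T^2}\int_0^T|U|^2\,dt .$$
Together with the description of the kernel this gives i).

Fourier decomposition shows that $\sum_{a=0}^{l-1}\Lambda(2\pi a/l)$ is the index on the fields with $Z(t+lT)=dh^lZ(t)$. For $l=q$ we get ii) from lemma 1.4. Under the hypothesis of iii), $\gamma|[0,lT]$ is shortest among all curves joining some $x$ to $h^lx$, so this index is zero.

For $U=Y_1+iY_2$ in $\ker I_0=W\otimes\C$ we have $\operatorname{Im}\langle U',U\rangle=\omega(Y_1,Y_2)$. This Hermitian form is nondegenerate of signature $(m,m)$. By first order perturbation theory, exactly $m$ of the $2m$ zero eigenvalues of $I_0$ become negative for small $\theta>0$. This is iv). \eop

We call an endomorphism $K$ of a symplectic vector space $(W,\omega)$ \emph{positive} if $\omega(\cdot,K\cdot)$ is symmetric and positive definite. In that case $W$ splits into $\omega$-orthogonal planes on which $K=a_jJ_j$, with $a_j>0$ and $J_j$ a compatible complex structure.

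The integral in the next lemma is the Lorentz--Finsler length of Abbondandolo, Benedetti and Polterovich [ABP], and such length bounds are studied in [ABP] and [H]. We prove the version we need, with its equality case.

\begin{lem}
Let $\dim W=2k$, let $K_t$, $0\le t\le T$, be a smooth family of positive endomorphisms, and let $B'=K_tB$, $B(0)=Id$. Suppose that no $B(t)$ has the eigenvalue $-1$. Then for $t>0$ the eigenvalues of $B(t)$ are $e^{\pm i\theta_j(t)}$ with $0<\theta_j(t)<\pi$, $j=1,\dots,k$, and
$$k\int_0^T(\det K_t)^{1/2k}\,dt\le\sum_{j=1}^k\theta_j(T).$$
If equality holds and $\det K_t$ is constant, then $K_t$ is constant.
\end{lem}
\pf The Cayley transform $A=(B-1)(B+1)^{-1}$ is infinitesimally symplectic, $1\pm A$ are invertible, and
$$A'=\tfrac12(1-A)K(1+A).$$
Hence $\omega(w,A'w)=\frac12\omega((1+A)w,K(1+A)w)>0$ for $w\ne0$. Since $A(0)=0$, the map $A(t)$ is positive for $t>0$. Its eigenvalues are $\pm ia_j$ with $a_j>0$, and $\theta_j=2\arctan a_j$. The map $J=A(-A^2)^{-1/2}$ is a compatible complex structure which commutes with $A$ and is smooth in $t>0$.

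Put $\Theta=\sum\theta_j$. Then $\Theta=\frac12\tr\varphi(A)$, where $\varphi(z)=2\arctan(\mp iz)$ near the positive and the negative imaginary axis respectively. We have $\varphi'(A)=-2J(1-A^2)^{-1}$, and so
$$\Theta'=\tfrac12\tr\big(\varphi'(A)A'\big)=\tfrac12\tr(-JK).$$
The map $-JK$ is symmetric and positive definite for the inner product $\omega(\cdot,J\cdot)$, and its determinant is $\det K$. The inequality of the arithmetic and geometric means gives $\Theta'\ge k(\det K)^{1/2k}$. As $\Theta(t)\to0$ for $t\to0$, the inequality follows.

If equality holds, then $K=(\det K)^{1/2k}J$ for $t>0$. Then $A'$ commutes with $J$, and differentiating $AJ=JA$ gives $AJ'=J'A$. Write $A=JP$, where $P$ commutes with $J$ and is diagonalizable with positive eigenvalues. Since $J'J=-JJ'$ we get $PJ'+J'P=0$. Hence $J'=0$. \eop

Finally we recall Reidemeister torsion [M]. Let $\Gamma$ be finite cyclic and $\rho:\Gamma\to U(1)$ a faithful character. Let $(X,X')$ be a compact smooth pair with a given $\Gamma$-covering, and suppose that its homology with coefficients twisted by $\rho$ vanishes. We then call the pair \emph{acyclic} and write $\tor(X,X')>0$ for the modulus of its torsion. We normalize so that a circle with holonomy $a\ne1$ has torsion $|1-\rho(a)|$.

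The torsion is invariant under homeomorphisms [Ch], under excision, and under collapsing a disc bundle to its base. If two of $X$, $X'$, $(X,X')$ are acyclic, then so is the third, and $\tor(X)=\tor(X')\tor(X,X')$.

\begin{lem}
Let $(X,X')\to(Q,Q')$ be a sphere bundle of pairs. In both of the following cases $(X,X')$ is acyclic.
\begin{enumerate}[i)]
\item It is the sphere bundle of an oriented vector bundle of rank $s$, the covering is pulled back from $Q$, and $(Q,Q')$ is acyclic. Then $\tor(X,X')=\tor(Q,Q')^{1-(-1)^s}$.
\item The fibre is a circle with holonomy $a^{\pm1}\ne1$. Then $\tor(X,X')=|1-\rho(a)|^{\chi(Q,Q')}$.
\end{enumerate}
\end{lem}
\pf i) The disc bundle has torsion $\tor(Q,Q')$. Relative to the sphere bundle, its chain complex is that of $(Q,Q')$ shifted by $s$, with torsion $\tor(Q,Q')^{(-1)^s}$. Take the quotient of these two numbers.

ii) Filter $X$ by the preimages of the skeleta of $Q$. A cell of dimension $d$ outside $Q'$ contributes the factor $|1-\rho(a)|^{(-1)^d}$. \eop

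Applying ii) to $L_q\to\C P^k$ gives $\tor(L_q)=|1-\rho(h)|^{k+1}$, where $h$ is the deck transformation $e^{2\pi i/q}$.

\begin{satz}
If $q$ is an odd prime power, the numbers $|1-e^{2\pi ib/q}|$ with $1\le b<q/2$ and $\gcd(b,q)=1$ are multiplicatively independent.
\end{satz}
\pf By lemma 8.1 and theorem 8.2 of [Wa], their quotients by the number with $b=1$ are independent units for $b>1$. The number with $b=1$ is not a unit. \eop

\section{$L_q$ as a P-manifold}

We begin by reading off the axes of the deck group from the topology of the quotient. The principle that torsion counts closed orbits is familiar from the work of Milnor and Fried, see [F]. We keep the notation $T=2\pi/q$.

\begin{lem}
Let $q$ be a prime $\ge5$ or $q=9$. Let a group $\Gamma$ act freely and isometrically on $\Sigma$, with $\Sigma/\Gamma$ homeomorphic to $L_q$. Let $h\in\Gamma$ correspond to $e^{2\pi i/q}$. Then $h$ has an axis, and every axis of $h$ has translation $\pm T$ modulo $2\pi$.
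\end{lem}
\pf The oriented axes of $h$ form the fixed point set $N^\Gamma$. The group $\Gamma$ acts freely and by translations on each corresponding orbit of $\Phi$. So to each component $F$ of $N^\Gamma$ belongs a unique generator $h_F\in\Gamma$ which translates these orbits by $T$. We have to show that $N^\Gamma\neq\emptyset$ and $h_F=h^{\pm1}$.

Let $p$ be the prime dividing $q$. The group $\Gamma$ fixes $e$. By lemma 1.5 the powers of $e$ span a subspace of codimension one in $H^*(N;\mathbb Q)$. Since $q$ is odd, $\Gamma$ acts trivially on $H^*(N;\mathbb Q)$. By the Lefschetz formula the fixed point set in $N$ of every element of $\Gamma$ has Euler characteristic $2k+2$. The Smith inequality (see chapter III of [Br]) gives
$$\sum_d\dim H^d(N^\Gamma;\Z_p)\le\sum_d\dim H^d(N;\Z_p)=2k+2=\chi(N^\Gamma).$$
Hence $N^\Gamma$ is not empty and has no odd cohomology modulo $p$. In particular $\chi(F)>0$ for every component $F$.

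Choose $\rho$ with $\rho(h)=e^{2\pi i/q}$. We compute the torsion of $X=S\Sigma/\Gamma$ in two ways. First, $X$ is the unit tangent bundle of the orientable manifold $\Sigma/\Gamma$ of odd dimension. Lemma 1.9 i) gives
$$\tor(X)=\tor(L_q)^2=|1-\rho(h)|^{2k+2}.$$

Secondly, let $\Gamma_1\subset\Gamma$ be the subgroup of order $p$, let $N_1$ be its fixed point set in $N$, and let $U$ be a closed invariant tubular neighbourhood of $N_1$. Denote by $X_0\subset X_1\subset X_U$ the parts of $X$ lying over $N^\Gamma\subset N_1\subset U$.

Outside $N_1$ the action of $\Gamma$ on $N$ is free. So after excision $(X,X_U)$ is an oriented circle bundle over $\big((N-\operatorname{int}U)/\Gamma,\,\partial U/\Gamma\big)$, and the covering is pulled back from this base. The twisted homology of the base is the part of $H_*(N,N_1;\C)$ on which $\Gamma$ acts by a faithful character. It is zero, because $\Gamma_1$ acts trivially on $H_*(N;\C)$ and on $H_*(N_1;\C)$. Lemma 1.9 i) with $s=2$ gives $\tor(X,X_U)=1$. Moreover $X_U$ is a disc bundle over $X_1$.

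If $q=p$, then $X_1=X_0$. If $q=9$, remove a tubular neighbourhood of $N^\Gamma$ from $N_1$. The group $\Gamma/\Gamma_1$ acts freely on the rest. Over the quotient, $X_1$ is a circle bundle whose fibres have holonomy $h^{\pm3}$. The relative Euler characteristic of this base is $(\chi(N_1)-\chi(N^\Gamma))/3=0$. So $\tor(X_1,X_0)=1$ by lemma 1.9 ii).

In both cases $\tor(X)=\tor(X_0)$. Over $F$ the space $X_0$ is a circle bundle with holonomy $h_F^{\pm1}$. Therefore
$$\prod_F|1-\rho(h_F)|^{\chi(F)}=|1-\rho(h)|^{2k+2}.$$
All $\chi(F)$ are positive, so theorem 1.10 forces $h_F=h^{\pm1}$ for every $F$. \eop

\begin{lem}
In the situation of lemma 2.1, $h$ has an axis with translation $T$, and
$$d(x,h^lx)\ge lT\qquad\mbox{for all } x\in\Sigma \mbox{ and } 1\le l\le q/2. \eqno(*)$$
\end{lem}
\pf The first claim follows by reversing an axis if necessary. The minimum $\delta>0$ of $d(x,h^lx)$ is the translation of an axis of $h^l$. If $\gcd(l,q)=1$, this geodesic is an axis of $h$, so $\delta\equiv\pm lT$ modulo $2\pi$. Since $lT<\pi$ we get $\delta\ge lT$. Otherwise $q=9$ and $l=3$. Then $3\delta\in2\pi\Z$, so $\delta\ge2\pi/3=3T$. \eop

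The inequality $(*)$ forces the axes to come in a large family.

\begin{lem}
Let $h$ be an isometry of $\Sigma$ with $h^q=Id$ which satisfies $(*)$, and let $\gamma$ be an axis with translation $T$. If $q=2$, then $\dim W=4k$. If $q\ge5$ is odd, then $\dim W\ge2k$.
\end{lem}
\pf We use lemma 1.7. We have $\Lambda(0)=0$, so $\Lambda=m$ on $(0,T)$, and $\Lambda(T)\le m$ by semicontinuity. If $q=2$, then $\Lambda(T)=2k$ by ii). Since $\dim V=4k$, the claim follows.

Let $q$ be odd and $2\le j\le q-2$. We show that $\Lambda(jT)=0$. If $\gcd(j,q)>1$, then $jT$ is a multiple of $2\pi/l$ for some $l\le q/3$, and iii) applies. Otherwise choose $l$ with $1\le l<q/2$ and $lj=aq\pm1$, $a\in\Z$. As $j\not\equiv\pm1$ modulo $q$, we have $l\ge2$. Then
$$0<\Big|\frac{2\pi a}{l}-jT\Big|=\frac Tl<T .$$
By i) and iii), $\Lambda$ vanishes on an open interval with end point $jT$. Hence $\Lambda(jT)=0$.

Now ii) reads $2\Lambda(T)=2k$, so $m\ge k$. \eop

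The case $q=2$ gives a short proof of the known result for projective spaces, compare [P] and [LS]. We need it at the end of the argument.

\begin{hl}
If $\Sigma$ has an isometric involution $h$ without fixed points, then $\Sigma$ is the unit sphere.
\end{hl}
\pf The minimum $\delta$ of $d(x,hx)$ is the translation of an axis, so $2\delta\in2\pi\Z$. The diameter of a $C_{2\pi}$-manifold is at most $\pi$. Hence $\delta=\pi$, and $(*)$ holds with $q=2$.

By lemma 2.3 the involution $dh^{-1}\circ\Phi_\pi$ of the connected manifold $S\Sigma$ has a fixed point at which its differential is the identity. So it is the identity. Thus every geodesic from $x$ reaches $hx$ at time $\pi$ and is minimal up to this point. Theorem 1.3 and lemma 1.5 finish the proof. \eop

In the next three statements $q\ge5$ is odd, and $h$ is an isometry of $\Sigma$ with $h^q=Id$ which satisfies $(*)$ and has an axis with translation $T$.

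\begin{lem}
The axes of $h$ with translation $T$ are the integral curves of a smooth unit vector field $\xi$ on $\Sigma$. Its flow $\psi_t$ is a free action of $\R/2\pi\Z$. Along each axis, $W$ consists of the fields $Y(t)=d\psi_tY(0)$ with $Y(0)\perp\xi$. Put $\lambda=g(\xi,\cdot)$ and define $f$ by $|\lambda\wedge d\lambda^k|=k!\,f\,d\!\vol$. Then $f>0$, the measure $\mu=f\,d\!\vol$ is invariant under $\psi_t$, and
$$\mu(\Sigma)=2^k\vol(S^n).$$
\end{lem}
\pf Let $C\subset S\Sigma$ be the fixed point set of $dh^{-1}\circ\Phi_T$. This map has finite order, so $C$ is a compact submanifold, and it is not empty. Its tangent space at $v$ is spanned by the flow direction and by the space $W$ of the axis through $v$.

By $(*)$ with $l=2$, these axes are minimal on all intervals of length $2T$. A field in $W$ which vanishes at $t$ also vanishes at $t+T$, so it is zero. With lemma 2.3 we conclude that $\dim W=2k$ and that $Y\mapsto Y(t)$ is an isomorphism $W\to\dot\gamma(t)^\perp$ for every $t$. Hence the projection $C\to\Sigma$ is a local diffeomorphism.

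It is also injective. Indeed, an axis through $x$ stays minimal beyond $hx$, so it is the only shortest geodesic from $x$ to $hx$. Thus $C\to\Sigma$ is a diffeomorphism. Its inverse is $\xi$, and it conjugates $\psi_t$ to $\Phi_t|C$. This gives the statements on $\psi_t$ and $W$.

The integral curves are geodesics, so $d\lambda(\xi,\cdot)=0$ and $\lambda$ is invariant. For $Y,Z\in W$ we have $Y'=\nabla_Y\xi$, and therefore
$$d\lambda(Y(t),Z(t))=-\omega(Y,Z).$$
So $\lambda$ is a contact form and $f>0$. It is a connection form of the circle bundle $\Sigma\to\Sigma/S^1$. By the Gysin sequence the base has the integral cohomology ring of $\C P^k$, generated by the Euler class. Hence $|\int_\Sigma\lambda\wedge d\lambda^k|=(2\pi)^{k+1}$. Finally $\vol(S^n)=2\pi^{k+1}/k!$. \eop

For the Hopf field of the unit sphere one has $f\equiv2^k$. The following inequality is the heart of the proof.

\begin{lem}
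Every integral curve $\gamma$ of $\xi$ satisfies
$$\frac1T\int_0^Tf(\gamma(t))^{1/k}\,dt\le2 .$$
If $f\equiv2^k$ along $\gamma$, then $|Y(t)|$ is constant on $[0,T]$ for every $Y\in W$.
\end{lem}
\pf Write $E_tY=Y(t)$ and $G_t(Y,Z)=\langle E_tY,E_tZ\rangle$ for $Y,Z\in W$. Then $G_t$ is a $T$-periodic family of inner products on $W$. Define $K_t$ by
$$G_t(K_tY,Z)=\omega(Y,Z).$$
We have $\omega(Y,K_tZ)=G_t(K_tY,K_tZ)$, so $K_t$ is positive. In a $G_t$-orthonormal basis one sees that $\det K_t=f(\gamma(t))^2$. Let $B'=K_tB$, $B(0)=Id$.

Every normal field along $\gamma$ has the form $Z(t)=E_tu(t)$ with a curve $u$ in $W$. The condition $Z(t+T)=e^{i\theta}dh\,Z(t)$ becomes $u(t+T)=e^{i\theta}u(t)$. The Jacobi equation for the fields in $W$ gives, for real $u$,
$$|Z'|^2-\langle R(Z,\dot\gamma)\dot\gamma,Z\rangle=G_t(u',u')-\omega(u,u')+\frac{d}{dt}\langle E_t'u,E_tu\rangle . \eqno(1)$$

Suppose that $u'=K_tu$. For $Y\in W$ we then have
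$$\langle Y,Z'\rangle-\langle Y',Z\rangle=G_t(u',Y)-\omega(u,Y)=0 .$$
Differentiating shows that $Z''+R(Z,\dot\gamma)\dot\gamma$ is orthogonal to all $Y(t)$, so $Z$ is a Jacobi field. On these fields $\tau$ acts by $u(0)\mapsto B(T)u(0)$. Hence
$$B(T)^q=Id. \eqno(2)$$

We claim that if $I_\theta$ is positive definite, then $e^{i\theta}$ is not an eigenvalue of $B(t_0)$ for any $t_0\in(0,T]$. Otherwise let $u_0$ be an eigenvector. Put $u(t)=B(t)u_0$ on $[0,t_0]$ and $u(t)=e^{i\theta}u_0$ on $[t_0,T]$. This defines a nonzero field $Z$ in the domain of $I_\theta$. Apply (1) to the real and imaginary parts of $u$ and add. The terms $G_t(u',u')-\omega(u,u')$ vanish on both intervals. The boundary terms at $0$ and $T$ cancel, since $u(T)=e^{i\theta}u(0)$. So $I_\theta(Z)=0$, a contradiction.

Put $\theta_*=4\pi/(q-1)$. By lemma 1.7 iii) with $l=2$ and $l=(q-1)/2$, the forms $I_\pi$ and $I_{\theta_*}$ have index zero. Neither $\pi$ nor $\theta_*$ lies in $T\Z$, so both forms are positive definite. By the claim for $\theta=\pi$, lemma 1.8 applies to $B$. By the claim for $\theta=\theta_*$, the continuous function $\max_j\theta_j(t)$, which starts at $0$, stays below $\theta_*$. Now $\theta_*<3T$ because $q>3$, and every $\theta_j(T)$ is a multiple of $T$ by (2). Hence $\theta_j(T)\le2T$, and lemma 1.8 gives
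$$k\int_0^Tf(\gamma(t))^{1/k}\,dt\le\sum_j\theta_j(T)\le2kT .$$

If $f\equiv2^k$ along $\gamma$, equality holds and $\det K_t$ is constant. By lemma 1.8, $K_t$ is constant on $[0,T]$, and then so is $G_t$. \eop

\begin{hl}
The field $\xi$ is a Killing field, and $\Sigma$ is the unit sphere.
\end{hl}
\pf Let $\bar\mu=\mu/\mu(\Sigma)$. This measure is invariant under $\psi_t$, so lemma 2.6 gives $\int f^{1/k}d\bar\mu\le2$. By Jensen's inequality
$$\frac{\vol(\Sigma)}{\mu(\Sigma)}=\int f^{-1}\,d\bar\mu\ \ge\ \Big(\int f^{1/k}\,d\bar\mu\Big)^{-k}\ \ge\ 2^{-k}.$$
By lemmas 1.5 and 2.5 the left hand side equals $2^{-k}$. So equality holds throughout, and strict convexity gives $f\equiv2^k$.

By lemmas 2.5 and 2.6, the flow $\psi_t$ preserves the length of the vectors orthogonal to $\xi$. It also preserves $\xi$ and $\xi^\perp$, so it consists of isometries. The action is free, so $\psi_\pi$ is an isometric involution without fixed points. Apply proposition 2.4. \eop

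We can now prove the main result.

\begin{satz}
Let $(M,g)$ be a Riemannian manifold of dimension $2k+1\ge3$ which has a finite covering space homeomorphic to $L_q$, where $q=2$ or $q\ge4$. Then all geodesics of $(M,g)$ are closed iff $g$ has constant curvature.
\end{satz}
\pf The universal cover is compact, so a metric of constant curvature has positive curvature and all its geodesics are closed.

Conversely, suppose that all geodesics are closed. The same then holds on every finite cover. By theorem 1.2 we may assume that the universal cover $\Sigma$ is a $C_{2\pi}$-manifold. The number $q$ has a divisor which is $2$, or $9$, or a prime $\ge5$. Passing to a further cover we may assume that $q$ equals this divisor. If $q=2$, we apply proposition 2.4. In the other cases we apply lemma 2.2 and proposition 2.7. \eop

\begin{ko}
Let $M$ be a P-manifold homeomorphic to a homogeneous spherical space form $S^n/\Gamma$ with $|\Gamma|\notin\{1,3\}$. Then $M$ has constant curvature.
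\end{ko}
\pf For even $n$ the space form is $\R P^n$, and the statement is proved in [P] and [LS]. Let $n$ be odd. By homogeneity every element of $\Gamma$ has constant displacement (see section 2.7 of [Wo]). Its eigenvalues therefore form a single conjugate pair, and an element of order $q$ defines a cover of $S^n/\Gamma$ isometric to $L_q$. If $|\Gamma|$ has a prime factor $q\ne3$, there is an element of that order. Otherwise $\Gamma$ is a $3$-group acting freely and orthogonally on a sphere. Then it is cyclic (see chapter 5 of [Wo]) and has an element of order $9$. Apply theorem 2.8. \eop

Theorem 2.8 also covers many inhomogeneous spaces. For example it applies to the three dimensional lens space $L(p,s)$ whenever $s\equiv\pm1$ modulo some divisor $q\ge4$ of $p$.

\section{Infinitesimal Zoll deformations}

We close by comparing theorem 2.8 with the linear theory. Let $g_0$ be the round metric. A symmetric tensor $b$ is an infinitesimal Zoll deformation if $\int_0^{2\pi}b(\dot\gamma,\dot\gamma)\,dt=0$ for every great circle $\gamma$. This is the first order condition for the geodesics to remain closed with period $2\pi$. It holds for $b=ug_0$ whenever $u$ is an odd function.

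On $S^2$ every such $ug_0$ is tangent to a curve of $C_{2\pi}$-metrics, by the theorem of Guillemin [Gu]. Moreover every finite subgroup of $O(3)$ which does not contain $-Id$ is the isometry group of such a metric; see theorem 1.1 in [L], which builds on work of Ambrozio and Guajardo. In higher dimensions Kiyohara [K] studied an obstruction of second order. No nonzero odd function descends to $\R P^n$, but many descend to $L_q$ when $q$ is odd.

\begin{satz}
Let $q\ge5$ be odd. Let $u\ne0$ be the real part of a homogeneous holomorphic polynomial on $\C^{k+1}$ whose degree $d$ is an odd multiple of $q$. Then $ug_0$ is an infinitesimal Zoll deformation on $L_q$. It is not tangent to any curve of metrics on $L_q$ whose geodesics are all closed.
\end{satz}
\pf The function $u$ is odd and invariant under $e^{2\pi i/q}$, which gives the first claim. By theorem 2.8 every metric of such a curve would have constant scalar curvature. But the variation of the scalar curvature in the direction $ug_0$ is $(n-1)\big(d(d+n-1)-n\big)u$, and this is not constant. \eop

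Two restrictions in theorem 2.8 come from the method, and we do not know whether they are necessary. For $q=3$ the path $B(t)$ of the round metric turns by the angle $4\pi/3$, so it passes through $-Id$. Beyond that point the length of a positive path is no longer controlled by its end points (see [ABP]), and lemma 1.8 is not available. For a general lens space the axes of the deck transformations fill only proper submanifolds, so they do not determine the volume.

\begin{thebibliography}{ABP}

\bibitem[ABP]{ABP} A. Abbondandolo, G. Benedetti, L. Polterovich, Lorentz--Finsler metrics on symplectic and contact transformation groups, arXiv:2210.02387.

\bibitem[Bo]{Bo} R. Bott, On the iteration of closed geodesics and the Sturm intersection theory, Comm. Pure Appl. Math. 9 (1956).

\bibitem[Br]{Br} G. Bredon, Introduction to compact transformation groups, Academic Press, 1972.

\bibitem[Bs]{Bs} A. Besse, Manifolds all of whose geodesics are closed, Springer, 1978.

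\bibitem[Ch]{Ch} T. Chapman, Topological invariance of Whitehead torsion, Amer. J. Math. 96 (1974).

\bibitem[D]{D} J. Dittmer, The Berger conjecture for three dimensional manifolds, arXiv:2610.41006.

\bibitem[F]{F} D. Fried, Lefschetz formulas for flows, Contemp. Math. 58, part III (1987).

\bibitem[G]{G} D. Gromoll, K. Grove, On metrics on $S^2$ all of whose geodesics are closed, Invent. Math. 65 (1981).

\bibitem[Gr]{Gr} L. Green, Auf Wiedersehensfl\"achen, Ann. of Math. 78 (1963).

\bibitem[Gu]{Gu} V. Guillemin, The Radon transform on Zoll surfaces, Adv. Math. 22 (1976).

\bibitem[H]{H} J. Hedicke, A causal characterisation of $\mathrm{Sp}^+_{\mathrm{ell}}(2n)$, arXiv:2211.03707.

\bibitem[K]{K} K. Kiyohara, On infinitesimal $C_{2\pi}$-deformations of standard metrics on spheres, Hokkaido Math. J. 13 (1984).

\bibitem[L]{L} C. Lange, Rigidity and deformations of Besse families of minimal hypersurfaces, arXiv:2610.33261.

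\bibitem[LS]{LS} S. Lin, B. Schmidt, Real projective spaces with all geodesics closed, Geom. Funct. Anal. 27 (2017).

\bibitem[M]{M} J. Milnor, Whitehead torsion, Bull. Amer. Math. Soc. 72 (1966).

\bibitem[P]{P} C. Pries, If all geodesics are closed on the projective plane, arXiv:0710.0951.

\bibitem[RW]{RW} M. Radeschi, B. Wilking, On the Berger conjecture for manifolds all of whose geodesics are closed, Invent. Math. 210 (2017).

\bibitem[Wa]{Wa} L. Washington, Introduction to cyclotomic fields, second edition, Springer, 1997.

\bibitem[We]{We} A. Weinstein, On the volume of manifolds all of whose geodesics are closed, J. Differential Geom. 9 (1974).

\bibitem[Wo]{Wo} J. Wolf, Spaces of constant curvature, sixth edition, AMS Chelsea, 2011.

\bibitem[Y]{Y} C. T. Yang, Odd-dimensional wiedersehen manifolds are spheres, J. Differential Geom. 15 (1980).

\end{thebibliography}

\end{document}
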